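\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\wD}{\widetilde{\Delta}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{remark}[theor]{Remark}

\begin{document}

\title{Non-abelian Hodge theory for dual complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove analogues of the theorems of Simpson, Carlson--Toledo and Gromov on
K\"ahler groups for the fundamental groups of dual complexes of degenerations,
in equal and in mixed characteristic. Every representation of such a group in
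a real reductive group deforms into a maximal compact subgroup. In particular,
irreducible real lattices of higher rank never occur, although $p$-adic ones do.
\end{abstract}

\maketitle

\section{Introduction}

When a smooth variety degenerates to a divisor with simple normal crossings,
the intersections of the components are recorded by a finite complex, the dual
complex. For a semistable degeneration over a complete field this complex is a
deformation retract of the Berkovich space of the variety~\cite{Ber}. Asking
which groups arise as its fundamental group is therefore the non-archimedean
form of Serre's problem on the fundamental groups of projective manifolds;
cf.~\cite{ABCKT}.

If the normal crossing variety is not required to be a limit of smooth
varieties, then every finitely presentable group occurs, by a theorem of
Kapovich and Koll\'ar~\cite{KK}. For actual degenerations,
Cartwright~\cite{Car} proved that the dual complex of a strictly semistable
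degeneration of surfaces is never homeomorphic to a closed surface of negative
Euler characteristic. He conjectured that it is not even homotopy equivalent
to one.

In this paper we develop a non-abelian Hodge theory on dual complexes, and use
it to decide the realisation problem for several classes of groups. In residue
characteristic zero the groups in question are quotients of projective groups,
so that classical Hodge theory has some bearing on them. We use no comparison
of this kind, and our results apply equally over $p$-adic fields and in
positive characteristic.

\subsection{Dual complexes and degeneration groups}

Let $R$ be a discrete valuation ring with algebraically closed residue field.
By a \emph{degeneration} we mean a regular scheme $\X$, flat and proper over
$R$, whose special fibre $\sum m_vX_v$ is a connected divisor with simple
normal crossings. The multiplicities $m_v$ are arbitrary. We always assume
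that $\X$ is either projective over $R$, or of relative dimension two.

The \emph{dual complex} $\Delta$ has one $k$-simplex for each connected
component of an intersection of $k+1$ distinct $X_v$. We call
$\Gamma=\pi_1(\Delta)$ a \emph{degeneration group}. The existence of the model
$\X$ is part of our hypotheses, and we make no claim about varieties for which
no such model is known.

There are two classical sources of examples. Mumford curves~\cite{Mum} realise
the finitely generated free groups. Products of these curves realise direct
products of free groups, since they have semistable models whose dual
complexes triangulate products of graphs; cf.~\cite{Har}. Secondly, $p$-adic
uniformisation~\cite{Mus} shows that every cocompact lattice in
$\mathrm{PGL}_d(\Q_p)$ has a subgroup of finite index which is a degeneration
group. For $d\geq 3$ these are infinite groups with property~(T).

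\subsection{Linear representations of degeneration groups}

Building on work of Corlette~\cite{Cor}, Simpson~\cite{Sim} proved that every
complex linear representation of a projective group can be deformed to the
monodromy of a variation of Hodge structure. Our main results say that for
degeneration groups one can go all the way to a unitary representation.

\begin{theor}\label{t1}
Let $\Gamma$ be a degeneration group, $L$ a real reductive group, and
$K\subset L$ a maximal compact subgroup. Then every point of $\Hom(\Gamma,L)$
can be joined by a continuous path to a point of $\Hom(\Gamma,K)$.
\end{theor}

For the general linear group the deformation can be made canonical.

\begin{theor}\label{t2}
If $\Gamma$ comes from a projective degeneration, then for every $r$ the
character variety $\Hom(\Gamma,\GL_r(\C))/\!\!/\GL_r(\C)$ has
$\Hom(\Gamma,U(r))/U(r)$ as a strong deformation retract.
\end{theor}

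For free and for free abelian groups the conclusion of Theorem~\ref{t2} is due
to Florentino and Lawton~\cite{FL1,FL2}. It fails for K\"ahler groups, as
one sees from the lattices in $\mathrm{Sp}_{2g}(\R)$ with $g\geq 2$.

\subsection{Analogues of restrictions on K\"ahler groups}

Carlson and Toledo~\cite{CT} showed that harmonic maps from compact K\"ahler
manifolds to real hyperbolic manifolds factor through circles or surfaces.
Gromov~\cite{Gro} showed that a K\"ahler group with positive first
$\ell^2$-Betti number is commensurable with a surface group; see
also~\cite{ABR}. Both results have counterparts in which graphs replace
surfaces. In the first of these no pinching of the curvature is needed.

\begin{theor}\label{t3}
Let $\Gamma$ be a degeneration group and $N$ a Hadamard manifold of negative
sectional curvature. Suppose that the image of
$\rho\colon\Gamma\to\operatorname{Isom}(N)$ is discrete and fixes no point at
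infinity. Then $\rho$ factors through a finitely generated virtually free group.
\end{theor}

The fundamental group of a closed hyperbolic surface is not virtually free, so
Cartwright's conjecture is a special case.

\begin{cor}
The dual complex of a degeneration is never homotopy equivalent to a closed
surface of negative Euler characteristic.
\end{cor}

\begin{theor}\label{t4}
If $\Gamma$ comes from a projective degeneration and $b_1^{(2)}(\Gamma)>0$,
then $\Gamma$ is virtually free. This applies in particular if $\Gamma$ has
infinitely many ends, or has deficiency at least two.
\end{theor}

We finally record the consequences for some familiar classes of groups.

\begin{theor}\label{t5}
The following statements hold:
\begin{enumerate}
\item\label{lattice} If a lattice in a connected semisimple Lie group $L$ with
trivial centre and no compact factors is a degeneration group, then
$L=\PSL_2(\R)^k$, and the lattice is virtually a product of $k$ free groups.
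\item\label{kazhdan} Every finite-dimensional complex representation of a
degeneration group with property~(T) is conjugate to a unitary one. In
particular, its homomorphisms to $\GL_r(\Z)$ have finite image.
\item\label{mcg} The mapping class group of a closed oriented surface of genus
$g\geq 3$ is not a degeneration group.
\item\label{raag} A right-angled Artin group is a degeneration group if and
only if it is a direct product of free groups.
\end{enumerate}
\end{theor}

\subsection{Structure of the paper}

In Section~\ref{s:weights} we extract from $\X$ a system of weights on
$\Delta$. In Section~\ref{s:harmonic} we show that maps which are harmonic for
these weights send triangles to flat triangles. Section~\ref{s:unitary}
contains the proofs of Theorems~\ref{t1} and~\ref{t2}, and
Section~\ref{s:further} those of Theorems~\ref{t3}, \ref{t4} and~\ref{t5}.

\section{Degenerations and the associated weighted complexes}\label{s:weights}

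Only fundamental groups matter here, so from now on $\Delta$ denotes the
$2$-skeleton of the dual complex, and $\wD$ its universal covering. We write
$E_v$ for the set of oriented edges starting at a vertex $v$. An oriented edge
$e$ has terminal vertex $t(e)$ and reverse $\bar e$. Within a given triangle we
name edges by their endpoints.

Suppose we are given real numbers $a(e)$ for the oriented edges, and $b(\tau)$
for the triangles. They define a quadratic form on $\R^{E_v}$,
$$
Q_v(x)=\sum_{e\in E_v}a(e)x_e^2+2\sum_{\tau\ni v}b(\tau)\,x_{e_1}x_{e_2}\ ,
$$
where $e_1,e_2\in E_v$ are the two sides of $\tau$ at $v$. The next lemma
packages the triple point formula and the Hodge index theorem. For reduced
degenerations of surfaces this is essentially the structure of a tropical
complex, which is also the basis of Cartwright's argument~\cite{Car}.

\begin{lem}\label{l:weights}
For every degeneration there are numbers $a(e)\in\R$, $b(\tau)>0$ and $c(e)>0$
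with the following properties.
\begin{enumerate}
\item[(a)] For every edge, $a(e)+a(\bar e)+\sum_{\tau\supset e}b(\tau)=0$.
\item[(b)] If $x\in\R^{E_v}$ satisfies $\sum c(e)x_e=0$, then $Q_v(x)\leq 0$.
In the case of equality, $x$ lies in the radical of $Q_v$.
\item[(c)] If the degeneration is projective, then $c(e)=c(\bar e)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n$ be the relative dimension. If $n\leq 1$, there are no triangles, and we
take $a=0$ and $c=1$. So let $n\geq 2$. If $\X$ is projective, we fix a
relatively ample class $H$ and let $h_v$ be its restriction to $X_v$. Otherwise
$n=2$. Then each $X_v$ is a smooth proper surface, hence projective, and we let
$h_v$ be any ample class on it. For divisors on $X_v$ we abbreviate
$\deg(D D' h_v^{n-2})$ by $D\cdot D'$.

An edge $e$ from $v$ to $w$ corresponds to a divisor $X_e\subset X_v$. Let
$q(e)=X_e\cdot X_e$, computed on $X_v$. A triangle $\tau$ corresponds to a
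stratum of dimension $n-2$. Let $d_\tau>0$ be its $H$-degree, with $d_\tau=1$
when $n=2$. By transversality, two distinct edges $e_1,e_2\in E_v$ satisfy
$X_{e_1}\cdot X_{e_2}=\sum d_\tau$, summed over the triangles containing both.

The divisor $\sum m_uX_u$ on $\X$ is principal. The restriction of
$\mathcal O(X_w)$ to $X_e$ is the normal bundle of $X_e$ in $X_v$, and
similarly with $v$ and $w$ interchanged. Taking degrees on $X_e$ therefore
gives
\begin{equation}\label{triple}
m_wq(e)+m_vq(\bar e)+\sum_{\tau=vwx\supset e}m_xd_\tau=0\ .
\end{equation}
We set
$$
a(e)=m_vm_w^2\,q(e)\ ,\qquad b(\tau)=m_vm_wm_x\,d_\tau\ ,\qquad
c(e)=m_vm_w\,(X_e\cdot h_v)\ .
$$
Then (a) is~\eqref{triple} multiplied by $m_vm_w$, and (c) is clear.

For (b) consider $D=\sum_{e\in E_v}m_{t(e)}x_eX_e$. We have
$Q_v(x)=m_v\,D\cdot D$ and $\sum c(e)x_e=m_v\,D\cdot h_v$. By the Hodge index
theorem the pairing is negative semidefinite on $h_v^\perp$, which gives the
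inequality. If equality holds, then $D$ is orthogonal to all of $h_v^\perp$ by
the Cauchy--Schwarz inequality. Being orthogonal to $h_v$ as well, it pairs
trivially with every divisor.
\end{proof}

\begin{remark}\label{r:cover}
Our restrictions use nothing about $\X$ beyond Lemma~\ref{l:weights}. Since the
weights lift to coverings of $\Delta$, the restrictions also hold for subgroups
of finite index in degeneration groups.
\end{remark}

Suppose that for each vertex $v$ we have a Euclidean vector space containing
vectors $\theta_e$, $e\in E_v$, and that $|\theta_e|=|\theta_{\bar e}|$ for all
$e$. We define $Q_v(\theta)$ by replacing products with scalar products.
Equivalently, we sum $Q_v$ over the coordinates in an orthonormal basis.

\begin{lem}\label{l:bochner}
For a vertex $v$ of a triangle $\tau$, let $e_1,e_2$ be the sides starting at
$v$, and $e_3$ the opposite side. Then
\begin{equation}\label{bochner}
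\sum_vQ_v(\theta)=\sum_\tau b(\tau)\sum_{v\in\tau}
\big(|\theta_{e_3}|^2-|\theta_{e_1}-\theta_{e_2}|^2\big)\ .
\end{equation}
The same identity holds on $\wD$ provided that $\sum|\theta_e|^2<\infty$.
\end{lem}

\begin{proof}
The terms $2b(\tau)\langle\theta_{e_1},\theta_{e_2}\rangle$ are the same on
both sides. The squared length of an unoriented edge has coefficient
$a(e)+a(\bar e)$ on the left, and $(1-2)\sum_{\tau\supset e}b(\tau)$ on the
right. These agree by Lemma~\ref{l:weights}(a). On $\wD$ all the sums converge
absolutely.
\end{proof}

\section{Harmonic maps from dual complexes}\label{s:harmonic}

Combinatorial Bochner formulae go back to Garland~\cite{Gar}. They were
applied to non-positively curved targets by Wang~\cite{Wan} and by Izeki and
Nayatani~\cite{IN}, under a spectral hypothesis on the links. We follow their
method, with the Hodge index theorem in place of that hypothesis.

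Let $N$ be a Hadamard manifold on which $\Gamma$ acts by isometries. We will
use the comparison inequality
\begin{equation}\label{compare}
|\log_xy-\log_xz|\leq d(y,z)\ ,
\end{equation}
where $\log_x$ is the inverse of the exponential map at $x$. Let $u$ be an
equivariant map from the vertices of $\wD$ to $N$. For an edge $e$ from $v$ to
$w$ put $\theta_e=\log_{u(v)}u(w)$. We call $u$ \emph{harmonic} if
$$
\sum_{e\in E_v}c(e)\theta_e=0\qquad\text{for all } v\ .
$$
When $c$ is not symmetric, this equation is not variational. The same happens
for the Hermitian harmonic maps of Jost and Yau~\cite{JY} on non-K\"ahler
manifolds. We therefore give a direct existence proof.

\begin{prop}\label{p:exist}
If $\Gamma$ fixes no point at infinity of $N$, then there is an equivariant
harmonic map.
\end{prop}

\begin{proof}
We may assume that $\Delta$ is not a point. Rescale the $c(e)$ at each vertex
to obtain numbers $p_e>0$ with $\sum_{e\in E_v}p_e=1$. They define an
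irreducible Markov chain on the vertices of $\Delta$. Let $\pi_v>0$ be its
stationary probability distribution. Fix an equivariant map $u_0$, and let $C$
bound the distances between the $u_0$-images of adjacent vertices.

For $0<\varepsilon<1$ consider the operator on equivariant maps which replaces
$u(v)$ by the barycentre of
$$
\varepsilon\,\delta_{u_0(v)}+(1-\varepsilon)\sum_{e\in E_v}p_e\,\delta_{u(t(e))}\ .
$$
The barycentre is $1$-Lipschitz for the $L^1$-Wasserstein
distance~\cite[Theorem~6.3]{Stu}. Hence this operator contracts the supremum
metric by the factor $1-\varepsilon$, and it has a fixed point
$u=u_\varepsilon$. With $z_v=\log_{u(v)}u_0(v)$, the fixed point equation reads
\begin{equation}\label{resolvent}
\varepsilon z_v+(1-\varepsilon)\sum_{e\in E_v}p_e\theta_e=0\ .
\end{equation}
The function $f(v)=|z_v|$ descends to $\Delta$. Let $F$ be its maximum.
By~\eqref{compare} we have $|\theta_e-z_v|\leq f(t(e))+C$, and
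by~\eqref{resolvent} we have $\sum p_e\langle\theta_e,z_v\rangle\leq 0$. Thus
$$
\sum_{e\in E_v}p_e|\theta_e|^2+f(v)^2\leq
\sum_{e\in E_v}p_e\big(f(t(e))+C\big)^2\ .
$$
We multiply by $\pi_v$ and sum over the vertices of $\Delta$. By stationarity
the squares of $f$ cancel, leaving
\begin{equation}\label{energy}
\sum_v\pi_v\sum_{e\in E_v}p_e|\theta_e|^2\leq 2CF+C^2\ .
\end{equation}

Suppose that $F\to\infty$ as $\varepsilon\to 0$. Fix a vertex $v_0$ of $\wD$,
and put $o=u_0(v_0)$ and $x=u_\varepsilon(v_0)$. By~\eqref{energy} all the
$|\theta_e|$ are $O(\sqrt F)$. Therefore $d(o,x)=F-O(\sqrt F)$, whereas
$d(x,\gamma x)=O(\sqrt F)$ for each fixed $\gamma\in\Gamma$.
By~\eqref{compare}, the angle at $o$ between $x$ and $\gamma x$ tends to zero.
Any accumulation point of $x$ at infinity is then fixed by $\Gamma$, contrary
to our assumption.

So $F$ stays bounded along a sequence $\varepsilon\to 0$. A subsequence of the
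$u_\varepsilon$ converges, and by~\eqref{resolvent} its limit is harmonic.
\end{proof}

The next result takes the place of the Siu--Sampson theorem.

\begin{prop}\label{p:flat}
Let $u$ be an equivariant harmonic map, and let $vwx$ be a triangle of $\wD$.
Then $\theta_{vw}$ and $\theta_{vx}$ are either linearly dependent, or they
span a plane of sectional curvature zero.
\end{prop}

\begin{proof}
By equivariance all the terms in~\eqref{bochner} are defined on $\Delta$. Each
term on the left is non-positive, by Lemma~\ref{l:weights}(b) applied to the
coordinates of $\theta$. Each term on the right is non-negative
by~\eqref{compare}. So they all vanish, and
$d(u(w),u(x))=|\theta_{vw}-\theta_{vx}|$.

If the two vectors are independent, this says that the angle at $u(v)$ equals
its Euclidean comparison angle. By the flat triangle
lemma~\cite[Proposition~II.2.9]{BH}, the three points then span a flat and
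totally geodesic triangle.
\end{proof}

\section{Unitary representations from arbitrary ones}\label{s:unitary}

We call a closed subgroup $L\subset\GL_m(\R)$ \emph{reductive} if, whenever it
contains an element with polar decomposition $e^Yk$, it contains $k$ and all
the $e^{tY}$, $t\in\R$. In a suitable basis, real and complex reductive
algebraic groups and their identity components are of this form. Let
$K=L\cap O(m)$, and let $\mathfrak p$ be the space of symmetric matrices in the
Lie algebra of $L$, with the norm $|Y|^2=\tr Y^2$. Then $N=L/K$ is a Hadamard
manifold, in which the geodesics through the base point are the curves
$e^{tY}K$. A plane in $\mathfrak p$ has curvature zero exactly when it consists
of commuting matrices; cf.~\cite[Chapter~II.10]{BH}.

\subsection{Scaling harmonic cocycles}

A \emph{cocycle} assigns to the oriented edges of $\Delta$ elements $A_e\in L$
such that $A_{\bar e}=A_e^{-1}$, and $A_{vw}A_{wx}=A_{vx}$ on every triangle.
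Fix a base vertex $v_0$ of $\wD$. For a vertex $v$ let $g_v$ be the product of
the $A_e$ along any path from $v_0$ to $v$. Then $g_{\gamma v}=\rho(\gamma)g_v$
for a homomorphism $\rho\colon\Gamma\to L$, the \emph{holonomy} of $A$, and
$u(v)=g_vK$ is a $\rho$-equivariant map.

Conversely, let $u$ be a $\rho$-equivariant map with $u(v_0)=K$. Choosing
representatives $g_v$ of the $u(v)$ equivariantly, with $g_{v_0}=1$, we obtain a
cocycle $A_{vw}=g_v^{-1}g_w$ which gives back $\rho$ and $u$.

Write $A_e=e^{Y_e}k_e$ with $Y_e\in\mathfrak p$ and $k_e\in K$. For $e\in E_v$,
translation by $g_v$ takes $Y_e$ to $\theta_e$. Thus $u$ is harmonic if and
only if $\sum_{e\in E_v}c(e)Y_e=0$ for all $v$, and we then call $A$ harmonic.
The following is the analogue of rescaling a Higgs field~\cite{Sim}.

\begin{lem}\label{l:scale}
If $A$ is a harmonic cocycle, then so is $A^s_e=e^{sY_e}k_e$ for every
$s\in\R$.
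\end{lem}

\begin{proof}
The relation $A_{\bar e}=A_e^{-1}$ means that $k_{\bar e}=k_e^{-1}$ and
$Y_{\bar e}=-\Ad(k_e^{-1})Y_e$. It is preserved by scaling, and so is the
harmonic equation.

On a triangle $vwx$ the matrices $Y_{vw}$ and $Y_{vx}$ commute, by
Proposition~\ref{p:flat}. The cocycle relation therefore becomes
$$
e^{\Ad(k_{vw})Y_{wx}}\,k_{vw}k_{wx}=e^{Y_{vx}-Y_{vw}}\,k_{vx}\ .
$$
By the uniqueness of polar decompositions, $k_{vw}k_{wx}=k_{vx}$ and
$\Ad(k_{vw})Y_{wx}=Y_{vx}-Y_{vw}$. Hence
$A^s_{vw}A^s_{wx}=e^{sY_{vw}}e^{s(Y_{vx}-Y_{vw})}k_{vx}=A^s_{vx}$.
\end{proof}

\subsection{Deformation into a compact subgroup}

We prove Theorem~\ref{t1} by induction on $\dim L$. Let
$\rho\colon\Gamma\to L$ be given.

Assume first that $\rho(\Gamma)$ fixes no point at infinity of $N$. This is
automatic if $\dim L=0$. Proposition~\ref{p:exist} provides a harmonic map $u$,
say with $u(v_0)=e^YK$. Conjugating along the path $e^{-tY}$, we may assume
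that $u(v_0)=K$. Then $\rho$ is the holonomy of a harmonic cocycle $A$. As $s$
goes from $1$ to $0$, the holonomies of the cocycles $A^s$ join $\rho$ to a
homomorphism with values in $K$.

Now assume that $\rho(\Gamma)$ fixes the endpoint of a ray $e^{tX}K$ with
$|X|=1$. Then for each $\gamma$ the matrices $e^{-tX}\rho(\gamma)e^{tX}$ remain
bounded as $t\to\infty$. In an eigenbasis of $X$ their entries are multiples of
real exponentials, so they converge to their block diagonal parts. This joins
$\rho$ to a homomorphism $\rho'$ with values in the centraliser $Z$ of $X$ in
$L$. The group $Z$ is reductive, because a matrix commuting with $X$ has polar
factors commuting with $X$.

Let $V_i$ be the eigenspaces of $X$, with eigenvalues $\lambda_i$. The
homomorphism
$$
\chi\colon Z\longrightarrow\R\ ,\qquad
\chi(g)=\sum_i\lambda_i\log|\det(g|_{V_i})|
$$
satisfies $\chi(e^Yk)=\tr(XY)$. Its kernel is thus reductive, and of smaller
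dimension than $L$. Since $e^{tX}$ is central in $Z$, the formula
$\rho'(\gamma)e^{-s\chi(\rho'(\gamma))X}$, $0\leq s\leq 1$, defines a path of
homomorphisms, which ends in $\Hom(\Gamma,\ker\chi)$. The induction hypothesis
finishes the proof of Theorem~\ref{t1}.

\subsection{Retraction of the character variety}

For Theorem~\ref{t2} we adapt the argument of Kempf and Ness~\cite{KN}. Let
$L=\GL_r(\C)$ and $K=U(r)$, and let $V$ be the set of vertices of $\Delta$. The
cocycles form an affine variety $\mathcal Z$, on which $L^V$ acts by
$(A\cdot g)_{vw}=g_v^{-1}A_{vw}g_w$. Holonomy identifies the quotient
$\mathcal M=\mathcal Z/\!\!/L^V$ with the character variety. Let
$\mathcal H\subset\mathcal Z$ be the closed subset of harmonic cocycles.

\begin{prop}\label{p:corr}
If $c(e)=c(\bar e)$ for all $e$, then the natural map
$\mathcal H/K^V\to\mathcal M$ is a homeomorphism.
\end{prop}

\begin{proof}
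The energy $E(A)=\sum_ec(e)|Y_e|^2$, summed over the oriented edges, is a proper
$K^V$-invariant function on $\mathcal Z$. For $X\in\mathfrak p^V$ put
$A(t)=A\cdot e^{tX}$. Then
$$
E(A(t))=\sum_{e=vw}c(e)\,d\big(e^{tX_v}K,\,A_ee^{tX_w}K\big)^2
$$
is real analytic and convex in $t$. By the symmetry of $c$, its derivative at
$0$ is
$$
-4\sum_v\Big\langle X_v,\sum_{e\in E_v}c(e)Y_e\Big\rangle\ .
$$
So $A$ is harmonic exactly when all these derivatives vanish.

If $E(A(t))$ is constant on an interval, then $A(t)=A$ for all $t$. Indeed, the
energy is then constant on $\R$, so that $A(t)$ is bounded. But in eigenbases
of the $X_v$ the entries of $A(t)$ are multiples of real exponentials.

On each fibre of $\mathcal Z\to\mathcal M$ the energy attains a minimum, and a
minimiser is harmonic. Thus our map is surjective.

Next let $A$ be harmonic. If its orbit were not closed, the Hilbert--Mumford
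criterion would give an $X$ for which $A(t)$ converges, as $t\to\infty$, to a
point outside the orbit. The function $E(A(t))$ would be convex and bounded on
$[0,\infty)$, with derivative zero at $0$. It would therefore be constant,
which forces $A(t)=A$, a contradiction. So $A$ lies in the unique closed orbit
in its fibre. Any other harmonic cocycle in this fibre is then of the form
$A(1)\cdot k$ for some $X$ and some $k\in K^V$. The convex function $E(A(t))$
is critical at both $0$ and $1$, hence constant in between, and $A(1)=A$. This
proves injectivity, and shows that harmonic cocycles minimise $E$ on their
fibres.

Finally, every compact subset of $\mathcal M$ is contained in the image of a
compact subset of $\mathcal Z$, by the properness of the quotient map on the
Kempf--Ness set~\cite{Nee}. Hence $E$ is bounded on its preimage in
$\mathcal H$. Our map is thus a proper continuous bijection onto a locally
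compact Hausdorff space, and so it is a homeomorphism.
\end{proof}

The maps $A\mapsto A^s$ on $\mathcal H$ are continuous in $(A,s)$ and commute
with $K^V$. They fix the unitary cocycles, and $A^0$ is unitary. By
Lemma~\ref{l:weights}(c) and Proposition~\ref{p:corr} they give a strong
deformation retraction of $\mathcal M$ onto $\Hom(\Gamma,K)/K$. This proves
Theorem~\ref{t2}.

\section{Further restrictions on degeneration groups}\label{s:further}

Both Theorem~\ref{t3} and Theorem~\ref{t4} will be reduced to the following
observation.

\begin{lem}\label{l:graph}
Let a group $\Lambda$ act properly and cocompactly on a connected locally
finite graph $T$, and let $\rho\colon\Gamma\to\Lambda$ be a homomorphism. If
there is a continuous $\rho$-equivariant map $u\colon\wD\to T$, then $\rho$
factors through a finitely generated virtually free group.
\end{lem}

\begin{proof}
Let $\widetilde\Lambda$ be the group of pairs consisting of an element of
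$\Lambda$ and a lift of it to the universal covering tree $\widetilde T$. It
acts properly and cocompactly on $\widetilde T$, so it is finitely generated
and virtually free. As $\wD$ is simply connected, $u$ lifts to a map
$\tilde u\colon\wD\to\widetilde T$. Each $\rho(\gamma)$ has a unique lift
$\tilde\gamma$ with $\tilde u\circ\gamma=\tilde\gamma\circ\tilde u$, and
$\gamma\mapsto(\rho(\gamma),\tilde\gamma)$ is the required homomorphism.
\end{proof}

Our graphs will be unions of compact segments, such that each segment meets
only finitely many others, and meets each of them in a point or an interval.
Such a union becomes a locally finite graph on subdividing at the endpoints of
these intersections.

\subsection{About Theorem~\ref{t3}}

Let $u$ be a harmonic map, as provided by Proposition~\ref{p:exist}. The
curvature is negative, so by Proposition~\ref{p:flat} the three vertices of any
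triangle are mapped into a single geodesic. We extend $u$ affinely over each
simplex, using arclength on that geodesic. This gives a continuous equivariant
map $\wD\to N$.

Its image $T$ is a connected union of geodesic segments, which fall into
finitely many orbits under $\Lambda=\rho(\Gamma)$. Being discrete, $\Lambda$
acts properly on $N$. Hence the family of segments is locally finite, and $T$
is a graph to which Lemma~\ref{l:graph} applies. This proves Theorem~\ref{t3}.

\subsection{About Theorem~\ref{t4}}

The strategy is that of~\cite{Gro,ABR}. A real function $f$ on the vertices of
$\wD$ is harmonic if $\sum_{e\in E_v}c(e)\,df(e)=0$ for all $v$, and it has
finite energy if $df$ is square summable. We extend such functions affinely
over the simplices.

\begin{lem}\label{l:wedge}
If $f$ and $g$ are harmonic functions of finite energy on $\wD$, then $df$ and
$dg$ are linearly dependent on every triangle.
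\end{lem}

\begin{proof}
Put $\alpha=df$ and $\beta=dg$. For $\theta=\alpha$ the right-hand side
of~\eqref{bochner} vanishes term by term. By Lemma~\ref{l:weights}(b) it
follows that $\alpha$ lies in the radical of every $Q_v$. This means that for
each edge $e=vw$,
\begin{equation}\label{balance}
a(e)\alpha_{vw}+\sum_{\tau=vwx\supset e}b(\tau)\alpha_{vx}=0\ .
\end{equation}
The same holds for $\beta$. Consider the square summable $2$-cochain
$\eta=\alpha\wedge\beta$ given by
$\eta(vwx)=\alpha_{vw}\beta_{vx}-\alpha_{vx}\beta_{vw}$. By~\eqref{balance},
$$
\sum_{\tau=vwx\supset e}b(\tau)\eta(vwx)
=-a(e)\alpha_{vw}\beta_{vw}+a(e)\alpha_{vw}\beta_{vw}=0\ .
$$
Thus $\sum_\tau b(\tau)\,\eta(\tau)\,d\varphi(\tau)=0$ for every square
summable $1$-cochain $\varphi$.

Let $f_k$ be obtained by truncating the values of $f$ at $\pm k$. The cochain
$\varphi_k(vw)=(f_k(v)+f_k(w))\beta_{vw}$ is square summable, and
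$d\varphi_k=df_k\wedge\beta$. Since $df_k\to\alpha$ in $\ell^2$ and $\beta$ is
bounded, $d\varphi_k\to\eta$ in $\ell^2$. Therefore
$\sum b(\tau)\eta(\tau)^2=0$, and $\eta=0$.
\end{proof}

Now suppose that $b_1^{(2)}(\Gamma)>0$ and that $c$ is symmetric. Then $\Gamma$
is not amenable, and $\wD$ carries a non-constant harmonic function $f$ of
finite energy; cf.~\cite{Luc}. The proof has two steps.

\subsubsection*{Step 1: $\Gamma$ has more than one end}

Put $\alpha=df$. Choose a value of $f$ which is not taken at any vertex, and a
connected component $\Sigma$ of the corresponding level set. Let $S$ be the set
of edges crossing $\Sigma$. For $e\in S$ define a non-zero vector
$\Phi_e\in\ell^2(\Gamma)$ by $\Phi_e(\gamma)=\alpha(\gamma e)$.

We apply Lemma~\ref{l:wedge} to $f$ and $f\circ\gamma$. It shows that the ratio
$\alpha(\gamma e)/\alpha(e)$ is the same for two edges of $S$ lying in a common
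triangle, and hence for all edges of $S$. So the $\Phi_e$ are all
proportional. If $S$ were infinite, it would contain an edge $e$ together with
infinitely many translates $\gamma_ie$. The $\Phi_{\gamma_ie}$ are right
translates of $\Phi_e$, so they would all equal $\pm\Phi_e$. This is impossible
for a non-zero vector in $\ell^2(\Gamma)$. Thus $S$ is finite.

Let $\sigma(e)$ be the sign of $\alpha(e)$ for $e\in S$, and zero otherwise.
This is a cocycle, so $\sigma=dh$ for a function $h$. If $\wD$ had only one
end, we could take $h$ to have finite support. Summation by parts would then
give $\sum c(e)\sigma(e)\alpha(e)=0$, because $f$ is harmonic. But this sum is
positive.

\subsubsection*{Step 2: $\Gamma$ is virtually free}

By Step~1 there is an infinite set $B$ of vertices, with infinite complement,
which is joined to its complement by only finitely many edges. Since $\Gamma$
is not amenable, there is an inequality $\|g\|_2\leq C\|dg\|_2$ for square
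summable functions on the vertices. We can therefore minimise
$\sum c(e)\,df(e)^2$ among the functions $f$ for which $f-1_B$ is square
summable.

The minimiser $f$ is harmonic of finite energy, and $f-1_B$ tends to zero at
infinity. In particular $f$ is not constant, and the maximum principle gives
$0<f<1$. It follows that $f\colon\wD\to(0,1)$ is proper.

Consider the map $u=(f\circ\gamma)_{\gamma\in\Gamma}\colon\wD\to\R^\Gamma$,
which is equivariant for the action permuting the coordinates. By
Lemma~\ref{l:wedge} it sends each simplex onto a segment or a point. As $f$ is
proper, a given simplex shares image points with only finitely many simplices.
Hence the image of $u$ is a connected locally finite graph on which $\Gamma$
acts properly and cocompactly. By Lemma~\ref{l:graph}, the identity of $\Gamma$
factors through a virtually free group. This proves Theorem~\ref{t4}.

\subsection{About Theorem~\ref{t5}}

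We treat the four statements in turn.

\subsubsection*{Statement~\ref{lattice}}

By Remark~\ref{r:cover} we may pass to a subgroup of finite index. So let
$\Gamma=\Lambda_1\times\dots\times\Lambda_k$, where $\Lambda_i$ is a
torsion-free irreducible lattice in a factor $L_i$ of $L$, and let
$\rho_i\colon\Gamma\to L_i$ be the projection. By the Borel density theorem,
$\Lambda_i$ fixes no point at infinity of the symmetric space $N_i$ of $L_i$.

Suppose that $L_i$ has real rank at least two. Then the inclusion
$\iota\colon\Lambda_i\to L_i$ is locally rigid~\cite{Mar}, meaning that its
conjugacy class is open in $\Hom(\Lambda_i,L_i)$. This class is also closed.
For if $g_j^{-1}\iota g_j$ converges, then each element of $\Lambda_i$ moves
the points $g_jo\in N_i$ by a bounded amount, where $o$ is a base point. There
is no fixed point at infinity, so the $g_j$ are bounded. Hence $\iota$ cannot
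be deformed into a compact subgroup. This contradicts Theorem~\ref{t1} applied
to $\rho_i$.

Thus every $L_i$ has rank one, and $N_i$ is negatively curved. By
Theorem~\ref{t3}, the torsion-free group $\Lambda_i$ embeds in a virtually free
group, so it is free. A cocompact lattice has cohomological dimension
$\dim N_i$, and a non-cocompact lattice of rank one has cohomological dimension
$\dim N_i-1$. Therefore $\dim N_i=2$, and $L_i=\PSL_2(\R)$.

\subsubsection*{Statement~\ref{kazhdan}}

By Theorem~\ref{t1}, a given representation $\rho$ in $\GL_r(\C)$ can be joined
to a unitary representation $\rho_0$. The adjoint representation of $\rho_0$ is
unitary, so property~(T) gives $H^1(\Gamma,\Ad\rho_0)=0$. By Weil's
criterion~\cite{Wei} the conjugacy class of $\rho_0$ is open. It is closed
because $\rho_0$ is semisimple. Hence it contains $\rho$. For the last
assertion, note that a bounded subgroup of $\GL_r(\Z)$ is finite.

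\begin{remark}
The cocompact lattices in $\mathrm{PGL}_3(\Q_p)$ show that the unitary
representations in Statement~\ref{kazhdan} may have infinite image. They also
show that representations over $p$-adic fields need not be bounded.
\end{remark}

\subsubsection*{Statement~\ref{mcg}}

The action on the homology of the surface defines a flat
$\mathrm{Sp}_{2g}(\R)$-bundle over the classifying space of the mapping class
group. For $g\geq 3$ its first Chern class is rationally non-zero, by work of
Meyer~\cite{Mey}. This class is unchanged by deformations of the
representation, and it vanishes rationally for flat $U(g)$-bundles. So the
conclusion of Theorem~\ref{t1} fails for these groups.

\subsubsection*{Statement~\ref{raag}}

We saw in the introduction that products of free groups occur. Suppose that a
right-angled Artin group $\Gamma$ is not such a product. Then its defining graph
is not complete multipartite, so it has an induced subgraph consisting of an
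edge and an isolated vertex. Consequently $\Gamma$ retracts onto $\Z^2*\Z$.

By Klein's combination theorem, $\Z^2*\Z$ is isomorphic to a non-elementary
discrete subgroup of $\PSL_2(\C)$. If $\Gamma$ were a degeneration group,
Theorem~\ref{t3} would factor the retraction through a virtually free group.
That group would contain $\Z^2$, which is impossible. This completes the proof
of Theorem~\ref{t5}.

\end{document}
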